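\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\mm{\overline{\mathcal{M}}}
\def\cM{\mathcal{M}}
\def\cC{\mathcal{C}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cW{\mathcal{W}}
\def\OO{\mathcal{O}}
\def\JJ{\overline{J}}
\def\PP{\mathbb{P}}
\def\ii{\sqrt{-1}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\vir}{\mathrm{virt}}

\begin{document}

\title{Non-abelian Brill-Noether loci and the slope of $\mm_g$ for $g\geq 40$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
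Farkas, Jensen and Payne used rank $2$ vector bundles with canonical determinant to find an effective divisor of slope less than $6+\frac{10}{g}$ in genus $13$. We prove that $\mm_g$ carries such a divisor for every $g\geq 40$, and a divisor of slope less than $6$ for every $g\geq 80$. We compute a divisor class attached to the universal non-abelian Brill-Noether locus in arbitrary genus, show that it is pseudoeffective, and estimate its coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Harris, Mumford and Eisenbud, the birational geometry of $\mm_g$ has been studied through its effective divisors. If $D$ is effective, contains no boundary divisor and has class $a\lambda-\sum_i b_i\delta_i$, its \emph{slope} is $s(D):=a/\min_i b_i$. Brill-Noether divisors have slope $6+\frac{12}{g+1}$ \cite{EH1}. Starting with \cite{FP}, syzygies provided many divisors of smaller slope, and Chen, Farkas and Morrison \cite{CFM} asked whether
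\begin{equation}\label{eq:cfm}
s(D)\geq 6+\frac{10}{g}
\end{equation}
always holds. It does for $g\leq 12$. The main theorem of Farkas, Jensen and Payne \cite[Theorem 1.1]{FJP} gives a counterexample in genus $13$. It is built from the loci
\[
SU_C(2,\omega,k):=\bigl\{E \mbox{ semistable of rank } 2:\ \det E\cong\omega_C,\ h^0(C,E)\geq k\bigr\},
\]
for $k=8$.

Two further advances have been made since. Farkas \cite{F}, using in part \cite{FV}, found counterexamples in genus $16$, $19$ and $20$, as well as a virtual one in genus $21$. Bakker and Grushevsky \cite{BG} showed that the least slope on $\mm_g$ has order $(\log g)^{-2}$. Their upper bound comes from the asymptotics of Weil-Petersson volumes, and they give no explicit genus from which on \eqref{eq:cfm} fails. Our main result covers all genera beyond a small explicit bound.

\begin{theorem}\label{thm:main}
For every $g\geq 40$ there is an effective divisor $D$ on $\mm_g$ with $s(D)<6+\frac{10}{g}$. For every $g\geq 80$ there is one with $s(D)<6$.
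\end{theorem}

The natural expectation is that \eqref{eq:cfm} fails exactly when $g\geq 13$. We fall short of this, since our estimates do not treat the remaining genera below $40$.

\subsection{The virtual class and its positivity}
Throughout the paper we set
\[
T:=\binom{k+1}{2},\qquad N:=3g-2,\qquad r:=N-T,
\]
so that $SU_C(2,\omega,k)$ has expected dimension $r-1$, and we assume
\begin{equation}\label{eq:hyp}
k\geq 8,\qquad r\geq 2,\qquad \lceil k/2\rceil^2\geq g+2.
\end{equation}
We push forward the $r$-th power of the relative canonical class of the universal Brill-Noether locus. Using this class, together with Viehweg's positivity theorem, is the idea of Farkas \cite{F} in genus $20$ and $21$. In arbitrary genus we do not know that the Brill-Noether locus keeps its dimension along every divisor of $\cM_g$, so what we can compute is a virtual class $\xi^{\vir}_{g,k}$. We show that excess components can only contribute effectively.

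\begin{theorem}\label{thm:psef}
Under the assumptions \eqref{eq:hyp}, the class $\xi^{\vir}_{g,k}$ is a limit of effective $\mathbb Q$-divisor classes on $\cM_g\cup\Delta_0$.
\end{theorem}

The class is defined in \S\ref{sec:locus} and computed in \S\ref{sec:class}. Theorem \ref{thm:psef} is proved in \S\ref{sec:psef}. In \S\ref{sec:Q} we rewrite the Schur $Q$-function appearing in the answer as a sum of positive terms, which makes the estimates of \S\ref{sec:slope} possible.

\section{The universal non-abelian Brill-Noether locus}\label{sec:locus}

We work over $\mathbb C$ with rational coefficients, and write $\delta:=\delta_0$ and $\kappa:=12\lambda-\delta$. We use two theorems of Teixidor on a general curve $C$ of genus $g$.
\begin{itemize}
\item[(T1)] The map $\Sym^2H^0(L)\to H^0(L^{\otimes 2})$ is injective for every line bundle $L$ of degree at most $g+1$ \cite{T1}.
\item[(T2)] The Mukai-Petri map $\mu_E\colon \Sym^2H^0(E)\to H^0(\Sym^2E)$ is injective for every semistable $E$ of rank $2$ with canonical determinant \cite{T2}.
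\end{itemize}

\begin{lemma}\label{lem:quadric}
The curves carrying a line bundle $L$ of degree at most $g-1$ for which $\Sym^2H^0(L)\to H^0(L^{\otimes2})$ is not injective form a locus of codimension at least $2$ in $\cM_g$.
\end{lemma}

\begin{proof}
Let $C'$ be a component of a stable curve in the closure of this locus. In a one-parameter degeneration, view the linear series as a space of rational functions and take the lattice of those regular at the generic point of $C'$. Restricting it to $C'$ gives a linear series of degree at most $g-1$ with a non-zero quadratic relation. By (T1), $C'$ is not a general curve of genus at least $g-2$.

A divisorial component, of class $a\lambda-\sum b_i\delta_i$, is therefore disjoint from two standard families. The first consists of an elliptic tail moving along a general curve of genus $g-1$, and gives $b_1=0$. The second consists of all genus $2$ tails attached to a fixed general pointed curve. Since $\psi,\delta_0,\delta_1$ are independent on $\mm_{2,1}$ and $10\lambda=\delta_0+2\delta_1$, it gives $a=5b_1$. Thus $a=0$, which is impossible for a non-zero effective divisor on $\cM_g$.
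\end{proof}

Let $\cM^\circ\subseteq\cM_g\cup\Delta_0$ be an open set with complement of codimension at least $2$, consisting of irreducible automorphism-free curves with at most one node, such that:
\begin{enumerate}
\item[(a)] the normalization carries no line bundle as in Lemma \ref{lem:quadric};
\item[(b)] there is no torsion free sheaf of rank $1$ with $\chi=0$ and $h^0\geq k/2$.
\end{enumerate}
Condition (a) holds for a general nodal curve by (T1). The Brill-Noether number in (b) is at most $-2$, so (b) holds for a general nodal curve, and outside codimension $2$ in $\cM_g$ by \cite{EH2}. We freely remove further subsets of codimension $2$. A general very ample divisor on the universal curve gives a smooth finite cover $\cM'\to\cM^\circ$, \'etale over $\Delta_0$, over which the universal curve $\pi$ has a section $\sigma$ avoiding the nodes.

A \emph{symplectic sheaf} is a torsion free sheaf $E$ of rank $2$ with a skew-symmetric isomorphism $E\cong E^*:=\mathcal Hom(E,\omega)$. By the local description in \cite{Fal}, the stack $\mathfrak S$ of symplectic sheaves over $\cM'$ is smooth. Near a sheaf which is not locally free, $\Delta_0$ is given by the determinant of a $2\times2$ matrix of local coordinates, and such sheaves form the codimension $4$ locus where this matrix vanishes. The stable locus $\cS\subseteq\mathfrak S$ has automorphism groups $\pm1$.

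For odd $j$ set $p_j:=\frac{j!}{2}\ch_j(-R\pi_*E)$. Then $2p_1$ is the theta class, which is relatively ample on the moduli space of semistable sheaves \cite{NR}. Grothendieck-Riemann-Roch, applied as in \cite[\S7]{FJP}, gives $K_{\cS/\cM'}=7\lambda-\delta-8p_1$.

Let $\cZ$ be the locus of semistable symplectic sheaves with $h^0\geq k$. By (b), it is contained in $\cS$ and is proper over $\cM'$. Where $h^0=k$, its virtual normal bundle is $\Sym^2H^0(E)^\vee$. Its virtual relative canonical class is thus
\[
\cK:=7\lambda-\delta+(k-7)p_1 .
\]
For $\Gamma=m\sigma$ with $m\gg0$, the space $H^0(E)$ is the intersection of the Lagrangian subbundles $\cW_1=\pi_*E(\Gamma)$ and $\cW_2=\pi_*(E/E(-\Gamma))$ of $\pi_*(E(\Gamma)/E(-\Gamma))$. Intersect $G(k,\cW_1)$ and $G(k,\cW_2)$ in the bundle of isotropic $k$-planes, and let $[\cZ]^{\vir}$ be the push-forward of the refined intersection class. By \cite{Pr, Mu}, its image in the semistable locus is the Schur $Q$-function
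\[
Q:=Q_{(k,\ldots,2,1)}(p_1,p_3,\ldots)=2^ks_{(k,\ldots,2,1)}.
\]
Here the $p_j$ play the role of power sums, so that $\sum_m Q_mz^m=\exp\bigl(2\sum_j p_jz^j/j\bigr)$.

\begin{definition}
The class $\xi^{\vir}_{g,k}\in CH^1(\cM^\circ)=\mathbb Q\langle\lambda,\delta\rangle$ is the push-forward of $\cK^r\cap[\cZ]^{\vir}$, divided by the degree of $\cM'\to\cM^\circ$.
\end{definition}

\section{The class of the virtual divisor}\label{sec:class}

The Torelli map from $\mm_g$ to the Satake compactification contracts all boundary divisors, and the map to the second Voronoi compactification contracts all except $\Delta_0$. General complete intersections on the two images give complete curves in $\cM^\circ$ whose degrees determine any class in $\mathbb Q\langle\lambda,\delta\rangle$. We may therefore work with a family $\pi\colon\cC\to B$ over a smooth complete curve in $\cM'$ transversal to $\Delta_0$, and regard $\lambda,\delta,\kappa$ as numbers.

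Put $K:=c_1(\omega_\pi)$ and $\psi:=\sigma^*K$. We write $\equiv$ for equality up to a multiple of $\psi$ whose coefficient does not depend on the family. The coefficients that occur come from integrals on a smooth fibre.

\subsection{Chern numbers on compactified Jacobians}
Let $\JJ\to B$ parametrize torsion free sheaves $L$ of rank $1$ with $\chi=0$, the universal sheaf being trivial along $\sigma$. It is smooth. The sheaves which are not locally free form a codimension $2$ locus $\Sigma$, consisting of $\delta$ Jacobians of dimension $g-1$. The universal sheaf is the push-forward of a line bundle $\cL$ on a small resolution $\cC'\to\cC\times_B\JJ$, of degree $1$ on the exceptional curves. Set
\[
\ell:=c_1(\cL)-K/2,\qquad q_j:=j!\,\ch_j(-R\pi_*L),\qquad \theta:=q_1,\qquad d_j:=\pi_*(K\ell^j).
\]
Note that $d_j=\frac{j!}{2}\ch_j\bigl(R\pi_*(L\otimes\omega)-R\pi_*(L\otimes\omega^{-1})\bigr)$. We assign \emph{defect} $j-1$ to $q_j$ and defect $j$ to $d_j$.

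\begin{lemma}\label{lem:defect}
A monomial of degree $g+1$ and defect at least $3$ in the $q_j$ and $d_j$ has integral $\equiv0$.
\end{lemma}

\begin{proof}
First normalize $L$ instead by $d_1=0$, using a rational twist. No section is then needed, and the monomial pushes forward to a combination of $\lambda$ and $\kappa$ on the stack of integral curves with at most one node or cusp. This push-forward commutes with base change, because compactified Jacobians of such curves form a flat family with integral fibres \cite{AIK}.

Fix a smooth curve $C'$ of genus $g-1$ and consider the curves $C'/D$, for $D\in\Sym^2C'$. On the diagonal we have $\kappa=0$ and $\lambda\neq0$, while $\kappa\neq0$ on $x+C'$. It thus suffices to prove vanishing on this family.

Its compactified Jacobian is the birational image of the $\PP^1$-bundle of quotients of $H^0(A|_D)$ over $\Pic^{g-1}(C')\times\Sym^2C'$. Let $w$ be the class of the quotient. Define the \emph{weight} of a class as its K\"unneth degree along $\Pic^{g-1}(C')$, giving $w$ weight $1$. Before normalization $q_j=w^j$ for $j>1$, and $q_1-w$ is the theta class. It follows that each generator has weight at most twice its degree minus its defect, and that its terms involving $w$ have strictly smaller weight. Integration along $\PP^1$ lowers the weight by at least one more. The result has weight at most $2(g+1)-3-2<2g-2$, so it pushes forward to zero.

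Returning to the normalization along $\sigma$ introduces factors $\sigma^*\ell^j$, to be counted with defect $j$. The corresponding push-forward is the restriction to $\sigma$ of a class $x\lambda+y\delta+zK$ on the universal curve. Counting weights on a fixed smooth curve gives $z=0$. Multiplying by $K$ and pushing forward replaces $\ell^j$ by $d_j$, so $x=y=0$ by the first case.
\end{proof}

\begin{lemma}\label{lem:chern}
Monomials of defect $1$ have integral $\equiv 0$. Moreover,
\begin{gather*}
\int\frac{\theta^{g+1}}{(g+1)!}\equiv\alpha_1:=\frac\lambda2-\frac\delta{12},\qquad
\int\frac{\theta^{g-2}q_3}{3(g-2)!}\equiv\alpha_2:=\frac\delta3-3\lambda,\\
\int\frac{\theta^{g-3}q_2^2}{8(g-3)!}\equiv\alpha_3:=\frac{5\lambda}2-\frac\delta4,\qquad
\int\frac{\theta^{g-2}q_2d_1}{(g-2)!}\equiv\kappa,\qquad \int\theta^{g-1}(d_1^2+d_2)\equiv0 .
\end{gather*}
\end{lemma}

\begin{proof}
The first claim follows from the involution $L\mapsto L^*$. Let
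\[
c:=c(-R\pi_*L)=\exp(\theta-q_2/2+q_3/3-\cdots).
\]
By the Porteous formula, modulo $\psi$, we have $c_{g+1}=0$, the class $c_g$ is that of the section $\OO((g-1)\sigma)$, and $c_{g-1}$ is that of the Abel map $x\mapsto\OO(x+(g-2)\sigma)$ of $\cC$. On the section, $\theta\equiv-\lambda$ and $d_1\equiv-\kappa/2$. On $\cC$,
\[
\theta\equiv K-(g-2)\sigma-\lambda,\qquad d_1\equiv K-(2g-2)\sigma-\kappa/2,\qquad d_2\equiv-2K^2+\kappa\sigma .
\]
Let $\alpha_1,\alpha_2,\alpha_3$ denote the first three integrals for the moment. Intersecting with $1,\theta,\theta^2$ gives
\begin{gather*}
\alpha_1+\alpha_2+\alpha_3\equiv0,\qquad (g+1)\alpha_1+(g-2)\alpha_2+(g-3)\alpha_3\equiv-\lambda,\\
(g+1)g\,\alpha_1+(g-2)(g-3)\alpha_2+(g-3)(g-4)\alpha_3\equiv\kappa-2g\lambda .
\end{gather*}
This system has the stated solution. The other two formulas come from $d_1c_g$ and $(d_1^2+d_2)c_{g-1}$.
\end{proof}

\subsection{The Hecke correspondence}
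Let $\mathcal P\to B$ parametrize semistable symplectic sheaves $E$ with a line in $E_\sigma$ lying in no rank $1$ subsheaf with $\chi=0$. Let $y$ be the class of the quotient of $E_\sigma$ by this line. Taking the kernel of the map from $E$ to the quotient makes $\mathcal P$ a $\PP^1$-bundle over the proper moduli stack of stable sheaves with $\chi=-1$ and a symplectic form with values in $\omega(-\sigma)$. It is also a $\PP^1$-bundle over the locus of stable $E$, with $y$ of degree $1$ on the fibres. Hence
\begin{equation}\label{eq:hecke}
\deg\bigl(p_1^r\cap[\cZ]^{\vir}|_B\bigr)=\int_{\mathcal P}y\,p_1^rQ.
\end{equation}

Introduce variables $t_1,t_3,\ldots$ and set $h(u):=\sum_jt_ju^j$ and $A_i:=(u\partial_u)^ih$. Define
\[
\Omega:=\alpha_1A_1^{g+1}+\frac{\alpha_2}2A_1^{g-2}A_3+\alpha_3A_1^{g-3}A_2^2-\frac{13\lambda-\delta}2A_1^{g-2}A_2+\frac{33\lambda-\delta}6A_1^{g-1}.
\]
For a fixed curve the next formula is well known, see \cite{JK}. Deriving it from a Hecke symmetry and a wall-crossing follows Szenes and Trapeznikova \cite{ST}.

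\begin{proposition}\label{prop:residue}
There is a rational number $c_0\neq0$, depending only on $g$, such that
\[
\int_{\mathcal P}y\,e^{\sum t_jp_j}\equiv c_0\,[u^N]\ \tfrac12\coth\bigl(\tfrac h2\bigr)\,\Omega .
\]
The integral over a smooth fibre of $\mathcal P\to B$ equals $c_0\,[u^{N-1}]\,\frac12\coth(\frac h2)A_1^g$.
\end{proposition}

\begin{proof}
Invert $t_1$, and for a power series $\varphi$ put $I(\varphi):=\int_{\mathcal P}\varphi(y)e^{\sum t_jp_j}$. Modulo $\psi$, both $y^2$ and $\sum t_jp_j+h(y)/2$ are pulled back from the moduli stack with $\chi=-1$. Hence $I(e^{h/2}\varphi)\equiv0$ for even $\varphi$. Taking $\varphi=u/\sinh(h/2)$ gives
\begin{equation}\label{eq:sym}
I(u)\equiv-I\bigl(u\coth(h/2)\bigr).
\end{equation}

To compute $I(\varphi)$ for even $\varphi$, consider symplectic sheaves with two lines in $E_\sigma$, carrying small parabolic weights and quotient classes $y_1,y_2$. There are two chambers, according to which weight is larger, and each moduli stack is the $\PP^1$-bundle $\PP(E_\sigma)$ over $\mathcal P$. The integral of $\varphi(y_1)y_2e^{\sum t_jp_j}$ is $I(\varphi)$ in the first chamber and $\equiv0$ in the second.

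We compare the two by localization on the master space \cite{Th}. This space is smooth because $\mathfrak S|_B$ is. It is proper because, up to the automorphisms $\pm1$, it is a union of components of the fixed stack of $E\mapsto E^*$ on the master space for parabolic sheaves \cite{MY}. The fixed locus coming from the wall is $\JJ$. It parametrizes the sheaves $L\oplus L^*$ with their two obvious lines. Give $L$ the equivariant weight $u$. Then $y_1\equiv u\equiv-y_2$, and moving the lines contributes the normal weights $\pm2u$. Up to a non-zero constant, we get
\begin{equation}\label{eq:wall}
I(\varphi)\equiv\operatorname*{Res}_{u=0}\frac{\varphi(u)}uR(u)\,du,\qquad
R(u):=\int_{\JJ}\frac{\exp\bigl(\sum_ih^{(i)}(u)q_i/i!\bigr)}{e(\cN^+)e(\cN^-)},
\end{equation}
where $\cN^\pm$ are the parts of weight $\pm2u$ of the tangent complex of $\mathfrak S$.

Pushing forward extensions of $\cL$ by $\cL^{-1}\otimes\omega$ gives a map $R\pi_*(\cL^{-2}\otimes\omega)[1]\to\cN^-$. It is an isomorphism away from $\Sigma$, and on infinitesimal automorphisms everywhere. Its cone is locally a square matrix invertible in codimension one, so it is an isomorphism. The same description of $\cN^+$ holds on the opposite small resolution. There the relevant line bundle has degree $-2$ on the exceptional curves, and its first higher direct image is a line bundle on $\Sigma$. Thus $\cN^+$ is the sum of $-R\pi_*(\cL^2\otimes\omega^{-1})$ and this line bundle.

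This line bundle and the normal bundle of $\Sigma$ are built from fibres of the Poincar\'e bundle, so they have trivial rational Chern classes. Serre duality and Grothendieck-Riemann-Roch now give
\[
\frac1{e(\cN^+)e(\cN^-)}=\pm(2u)^{2-2g}\exp\Bigl(-\frac{d_1}u+\frac{d_2}{2u^2}-\cdots\Bigr)\Bigl(1+\frac{[\Sigma]}{4u^2}\Bigr).
\]
Classes of positive defect vanish on $\Sigma$. By Lemmas \ref{lem:defect} and \ref{lem:chern},
\[
R(u)\equiv\pm(2u)^{2-2g}h'^g\Bigl(\alpha_1h'+\frac{\alpha_2h'''}{2h'^2}+\frac{\alpha_3h''^2}{h'^3}-\frac{\kappa h''}{2uh'^2}+\frac\delta{4u^2h'}\Bigr)=\pm2^{2-2g}\frac{\Omega}{u^{N+1}} .
\]
On a smooth fibre the same argument gives $R(u)=\pm(2u)^{2-2g}h'^g$, with the same sign. We conclude by \eqref{eq:sym} and \eqref{eq:wall}.
\end{proof}

\subsection{The virtual class}
Put $G_i:=p_1^{r-i}Q$ and $G:=G_0$. We evaluate polynomials in the $p_j$ at
\[
p_j=s+j\zeta .
\]
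For a polynomial $F(s,\zeta)$, with $B_q$ denoting the Bernoulli numbers, define
\begin{equation}\label{eq:functional}
\{F\}_j:=\partial_\zeta^j\Big|_{\zeta=0}\Bigl(\sum_{q\geq2}\frac{B_q}{q!}\,\partial_s^{q-1}F(0,\zeta)+\int_{-\zeta}^0F(s,\zeta)\,ds\Bigr).
\end{equation}
We need the six numbers
\begin{gather*}
X:=\{G\}_{g+1},\qquad Z_1:=\{G_1\}_g,\qquad Z_2:=\{G_2\}_{g-1},\\
U:=\{G\}_{g-1},\qquad V:=\{sG\}_g,\qquad W:=\{s^2G\}_{g+1},
\end{gather*}
and the classes
\begin{gather*}
\mathbf B:=(g+3)\lambda-\tfrac{g+1}6\delta,\qquad
\mathbf P:=(3g-1)\lambda-\tfrac{2g-1}6\delta,\qquad
\mathbf L:=\tfrac{(g-1)(g-2)}{k-7}(7\lambda-\delta)-2\mathbf P,\\
\mathbf U:=\tfrac{(g+13)(2g-1)}2\lambda-\tfrac{g^2+17g-11}{12}\delta,\qquad
\mathbf V:=\tfrac{g^2-9g-6}2\lambda+\tfrac{5g+2}{12}\delta .
\end{gather*}

\begin{theorem}\label{thm:class}
There is a rational number $c\neq0$ with $cZ_1\geq0$ such that
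\[
\xi^{\vir}_{g,k}=c\Bigl(\frac12\Bigl(gX-\frac Wg\Bigr)\mathbf B+rZ_1\mathbf L+r(r-1)Z_2\mathbf P+U\mathbf U+\frac Vg\mathbf V\Bigr).
\]
\end{theorem}

\begin{proof}
We obtain \eqref{eq:hecke} by applying the operator $G(\partial_{t_1},\partial_{t_3},\ldots)$ at $t=0$ to Proposition \ref{prop:residue}. The resulting multiple of $\psi$ is zero. Indeed, over a fixed curve in $\cM^\circ$, the number \eqref{eq:hecke} divided by the degree of the multisection does not depend on the multisection. The corresponding ratio for $\psi$ changes when we add fibres to its linear system.

Let $D_i:=\sum_jj^i\,\partial/\partial p_j$, so that $D_1=\partial_\zeta$. Consider a monomial $A_1^jm(A_2,A_3)$ of $\Omega$. Since
\[
\tfrac12\coth\tfrac h2=\frac1h+\sum_{q\geq2}\frac{B_q}{q!}h^{q-1}
\quad\mbox{and}\quad
\int_{-\zeta}^0e^{sh+\zeta A_1}ds=\frac{e^{\zeta A_1}-e^{\zeta(A_1-h)}}h,
\]
our operator sends $[u^N]\bigl(\frac12\coth(\frac h2)A_1^j-(A_1-h)^j/h\bigr)m(A_2,A_3)$ to $\{m(D_2,D_3)G\}_j$.

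The subtracted terms add up to a polynomial in the $t_j$, being a difference of polynomials. This polynomial has degree at most $1$ in $t_1$, because $A_1-h$ does not involve $t_1$. It is therefore killed by the operator, as $p_1^2$ divides $G$. Put
\[
x_1:=\{sD_2G\}_{g-1},\quad x_2:=\{D_2G\}_{g-2},\quad x_3:=\{D_3G\}_{g-2},\quad x_4:=\{D_2^2G\}_{g-3}.
\]
We have shown that \eqref{eq:hecke} equals
\begin{equation}\label{eq:raw}
c_0\Bigl(\alpha_1X+\frac{\alpha_2}2x_3+\alpha_3x_4-\frac{13\lambda-\delta}2x_2+\frac{33\lambda-\delta}6U\Bigr).
\end{equation}

Weighted homogeneity of $G$ gives
\[
(sD_1+\zeta D_2)G=NG,\qquad (D_3+sD_1D_2+\zeta D_2^2)G=ND_2G .
\]
For $m\geq1$, the Virasoro operator $\sum_j(j+2m)p_j\partial_{p_{j+2m}}+\frac12\sum_{i+j=2m}ij\,\partial_{p_i}\partial_{p_j}$ acts on Schur functions by removing border strips of length $2m$. A staircase has none, so these operators kill $Q$. Summing over $m$ and using the Leibniz rule, we find
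\[
\Bigl(\frac12D_1^2+\frac s2(D_2-D_1)+\frac\zeta4(D_3-2D_2+D_1)\Bigr)G=rD_1G_1-\binom r2G_2 .
\]
We have $\{\partial_\zeta F\}_j=\{F\}_{j+1}$ whenever $s+\zeta$ divides $F$. The three identities thus yield
\begin{gather*}
W+gx_1=NV,\qquad V+(g-1)x_2=NU,\qquad x_3+x_1+(g-2)x_4=Nx_2,\\
X+x_1-V+\tfrac{g-1}2(x_3-2x_2+U)=2rZ_1-r(r-1)Z_2 .
\end{gather*}

The degree of $p_1^{r-1}$ on a general fibre of $\cZ$ is $c_0Z_1$, which is non-negative by (T2). On $B$ we have $\cK^r=(k-7)^rp_1^r+r(k-7)^{r-1}(7\lambda-\delta)p_1^{r-1}$. Eliminating $x_1,\ldots,x_4$ from \eqref{eq:raw} gives the formula, with $c=c_0(k-7)^r/((g-1)(g-2))$.
\end{proof}

\section{Pseudoeffectivity of the virtual class}\label{sec:psef}

The following positivity statement replaces transversality in codimension one.

\begin{lemma}\label{lem:nef}
Let $[C]\in\cM^\circ$, and let $E_t$ be a family of semistable symplectic sheaves on $C$ over a smooth complete curve. Let $\mathcal A$ be a line subbundle of $\Sym^2\cW_1$ whose fibres lie in $\Sym^2H^0(E_t)$ and are killed by $\mu_{E_t}$ on the smooth locus of $C$. Then $\deg\mathcal A\leq0$.
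\end{lemma}

\begin{proof}
Write a non-zero $q\in\mathcal A_t$ as $\sum s_i^2$, where the $s_i$ form a basis of a subspace $H\subseteq H^0(E_t)$. For a smooth point $x\notin\Gamma$, trivialize $\omega_x$ and define an endomorphism of $H$ by
\[
N_x(s):=\sum_i\langle s(x),s_i(x)\rangle s_i .
\]
For fixed points $x_1,\ldots,x_m$, the trace of $N_{x_1}\cdots N_{x_m}$ is a form of degree $m$ in $q$. It defines a section of $\mathcal A^{-m}$.

If $\deg\mathcal A>0$, all these traces vanish, so the $N_x$ generate a nilpotent algebra. Some $s\neq0$ is then killed by every $N_x$, that is, $s\wedge s_i=0$ for all $i$. Hence $H$ generates a subsheaf of rank $1$. By semistability it induces a line bundle of degree at most $g-1$ on the normalization, on which $\sum s_i^2=0$. This contradicts (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:psef}]
Let $\cN$ be the normal bundle of $G(k,\cW_2)$ in the isotropic Grassmann bundle. The refined intersection class is a positive combination of the classes $0^!_{\cN}[\mathfrak c]$, where $\mathfrak c$ runs over the components of the normal cone. Each $\mathfrak c$ is invariant under translation by the tangent bundle $\mathcal T$ of the total space of $G(k,\cW_1)$, see \cite[Lemma 3.2]{BF}.

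At a point $(E,H)$ we have $\cN^\vee=H\cdot\cW_2\subseteq\Sym^2\cW_2$. An element annihilating the variations of $H$ lies in $\Sym^2H^0(E)$. If it also annihilates the deformations of $E$ given by principal parts at smooth points, then it is killed by $\mu_E$. By (T2), the intersection is therefore transversal over a general curve. The components $\mathfrak c$ dominating $\cM'$ contribute the class of the closure $\cZ^\circ$ of the generic fibre of $\cZ$.

\emph{The vertical components.} Only those $\mathfrak c$ whose support maps onto a divisor $Y\subseteq\cM'$ matter. After a modification of the support, the cokernel of $\mathcal T\to\cN$ modulo torsion is a vector bundle $\mathcal Q$. By translation invariance, the strict transform of $\mathfrak c$ is the preimage of a cone $\mathfrak c'\subseteq\mathcal Q$. Thus $0^!_{\cN}[\mathfrak c]$ is the push-forward of $0^!_{\mathcal Q}[\mathfrak c']$.

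Every fibre of $\mathcal Q^\vee\subseteq\cN^\vee$ annihilates $\mathcal T$. By Lemma \ref{lem:nef}, $\mathcal Q$ is nef on the fibres over $Y$. So is $\cK$. By the theorem of Fulton and Lazarsfeld \cite{FL}, a cone class in a nef bundle has non-negative degree against a nef divisor. Hence $\mathfrak c$ contributes a non-negative multiple of $Y$.

\emph{The horizontal part.} Locally $\cZ$ is the preimage of the variety $\mathcal D$ of symmetric matrices of corank at least $k$, under a map from $\cS$ to a space of symmetric matrices. The variety $\mathcal D$ is $\mathbb Q$-Gorenstein with canonical singularities: its resolution by a choice of $k$-plane in the kernel has discrepancy $(k-1)/2$. By (T2), the generic fibre of $\cZ$ has canonical singularities and canonical class $\cK$.

Let $\cZ^\nu$ be the normalization of $\cZ^\circ$. Locally $\cZ^\circ$ is a union of generically reduced components, of the expected codimension, of the locus cut out in $\cS\times\mathcal D$ by the equations of the graph. Apply adjunction one equation at a time, normalizing at each step. Since the different is effective, $\cK-K_{\cZ^\nu/\cM'}$ is an effective vertical $\mathbb Q$-divisor.

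Let $\widetilde\cZ$ be a resolution of $\cZ^\nu$, and let $f$ denote the maps to $\cM'$. For sufficiently divisible $m$ we obtain an injection
\[
f_*\omega^{\otimes m}_{\widetilde\cZ/\cM'}\hookrightarrow f_*\OO_{\cZ^\nu}(m\cK),
\]
which is generically an isomorphism. The source is weakly positive by Viehweg's theorem \cite{Vi}, so the first Chern class of the target is pseudoeffective. This class equals $\frac{m^r}{r!}f_*(\cK^r\cap[\cZ^\circ])+O(m^{r-1})$. Letting $m\to\infty$ finishes the proof.
\end{proof}

\section{A positive expansion of the staircase $Q$-function}\label{sec:Q}

We regard a subset $I\subseteq\{1,\ldots,k\}$ as a strict partition, and write $|I|$ for the sum of its elements. Let $e_I$ be the number of shifted standard tableaux of shape $I$, divided by $|I|!$. Put
\[
\gamma_i(s):=(s+i-1)(s+i-3)\cdots(s-i+1),\qquad \gamma_0:=1,\qquad \gamma_I:=\prod_{i\in I}\gamma_i .
\]
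Expansions of the following type are known for Umemura polynomials \cite{NOOU, KT}. For the facts on $Q$-functions used below, see \cite[III.8]{Mac} and \cite{Pr}.

\begin{proposition}\label{prop:Q}
At $p_j=s+j\zeta$ one has $Q=2^T\sum e_Ie_J\,\gamma_I(s)\,\zeta^{|J|}$, the sum being over all decompositions $\{1,\ldots,k\}=I\sqcup J$.
\end{proposition}

\begin{proof}
Put $z=\tanh(v/2)$ and $x=z/(1-z^2)=\frac12\sinh v$, so that $\sum Q_mz^m=e^{sv+2\zeta x}$. Write $\Pi(z):=\prod_{i<j}\frac{z_i-z_j}{z_i+z_j}$, expanded for $|z_1|\gg\cdots\gg|z_k|$. For $\alpha\in\mathbb Z^k$, let $Q_\alpha$ be the coefficient of $z^\alpha$ in $\Pi(z)\prod_ie^{sv_i+2\zeta x_i}$. When the $|\alpha_i|$ are distinct, $Q_\alpha$ is alternating in $\alpha$ and vanishes if an entry is negative. Hence $k!\,Q$ is the constant term of
\[
\det(z_i^{-j}-z_i^j)\,\Pi(z)\prod_ie^{sv_i+2\zeta x_i},
\]
with columns $j=k,\ldots,1$. Vandermonde's formula gives $\det(z_i^{-j}-z_i^j)\Pi(z)=\det(x_i^{-j})\Pi(\tanh v)$. Moreover $dz/z=dx/(x\cosh v)$. So $k!\,Q$ is the constant term, in the variables $x_i$, of
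\begin{equation}\label{eq:ct}
\det(x_i^{-j})\,e^{2\zeta\sum x_i}\cdot\Pi(\tanh v)\prod_iF(x_i),\qquad F(x):=\frac{e^{sv}}{\cosh v}=\sum_{i\geq0}\gamma_i(s)\frac{(2x)^i}{i!}.
\end{equation}

By Schur's identity, $\Pi(\tanh v)\prod F(x_i)$ is the Pfaffian of the kernel
\[
\Phi(x,x'):=F(x)F(x')\,\frac{\tanh v-\tanh v'}{\tanh v+\tanh v'},
\]
where for odd $k$ we adjoin $x_{k+1}=0$. Since $x\partial_x=\tanh(v)\partial_v$, differentiation shows that $(x\partial_x+x'\partial_{x'})\Phi=(x\partial_x-x'\partial_{x'})F(x)F(x')$. Therefore
\[
\Phi=\frac{x-x'}{x+x'}+\sum_{(i,j)\neq(0,0)}\frac{i-j}{i+j}\,\gamma_i\gamma_j\frac{(2x)^i(2x')^j}{i!\,j!}.
\]
The minor summation formula for the Pfaffian of a sum, together with the Pfaffian formula for the functions $P_I$ (see \cite{Ok}), turns this Pfaffian into $\Pi(x)\sum_I2^{|I|}e_I\gamma_I\,P_I(x)$, summed over all strict partitions.

By the Cauchy identity, the constant term of $\det(x_i^{-j})e^{2\zeta\sum x_i}\Pi(x)P_I(x)$ is $k!$ times the skew function $Q_{(k,\ldots,1)/I}$ evaluated at $p=(\zeta,0,0,\ldots)$. This function vanishes unless $I\subseteq\{1,\ldots,k\}$. In that case it equals $Q_J$ for the complement $J$, and its value is $2^{|J|}e_J\zeta^{|J|}$. Substituting in \eqref{eq:ct} proves the claim.
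\end{proof}

On the imaginary axis all terms have the same sign. Write $\gamma_i(\ii\,t)=(\ii)^ic_i(t)$, so that $c_0=1$, $c_1=t$ and $c_{i+1}=(t^2+i^2)c_{i-1}$. Put $c_I:=\prod_{i\in I}c_i$ and
\[
f(t,\eta):=\sum_{I\sqcup J}e_Ie_J\,c_I(t)\,\eta^{|J|}=:\sum_jf_j(t)\eta^j .
\]

\begin{lemma}\label{lem:ratio}
For $t>0$, set $\rho(t):=\coth(\pi t/2)\sqrt{k^2+t^2}$. Then
\[
\frac{(T-j)f_j}{\rho(t)}\leq(j+1)f_{j+1}\leq\frac{(T-j)f_j}t .
\]
\end{lemma}

\begin{proof}
We have $|I|e_I=\sum e_{I^-}$, where $I^-$ runs over the shapes obtained by removing a box. Removing a box from $J$ adds one to its complement, so
\[
(j+1)f_{j+1}=\sum_{|J|=j}e_J\sum_{I^-}e_{I^-}c_{I^-} .
\]
It suffices to show that $\rho_i:=c_i/c_{i-1}$ lies between $t$ and $\rho(t)$. The lower bound holds for $i=1,2$, and $\rho_{i+2}\geq\rho_i$. For the upper bound, $\pi c_i$ is $2^i|\Gamma(\frac{i+1+\ii t}2)|^2$ times $\cosh\frac{\pi t}2$ or $\sinh\frac{\pi t}2$, according to the parity of $i$. Now use $|\Gamma(z+\frac12)|^2\leq|z||\Gamma(z)|^2$ for $\operatorname{Re}z\geq\frac14$ \cite{Ra}.
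\end{proof}

\section{The slope of $\mm_g$}\label{sec:slope}

Let $g\geq40$, and let $k$ be the largest integer with $3T\leq8g-5$. Thus $k\geq14$ and
\[
3T+5\leq8g\leq3(T+k+1)+4 .
\]
Put $n:=2g-3$ and $\iota:=\sqrt{2T-n}$. These bounds give
\begin{equation}\label{eq:num}
\begin{gathered}
r\geq\tfrac{g-1}3\geq\tfrac{T-1}8\geq13,\qquad g+2\leq\tfrac{k^2}4,\qquad g\leq\tfrac{k(k-7)}2,\qquad g+1\leq\tfrac45(T-g),\\
n>k+\tfrac{k(k+2)}4,\qquad \iota\leq0.825k,\qquad n\geq5.5k,\qquad n\geq5.88k\ \mbox{ if }k\geq15 .
\end{gathered}
\end{equation}
In particular \eqref{eq:hyp} holds. Set
\[
\varepsilon:=\frac{19}{2g}\ \mbox{ for }g<80,\qquad\varepsilon:=-\frac8{5g}\ \mbox{ for }g\geq80 .
\]
In this section $\mathbf B,\mathbf P,\mathbf L,\mathbf U,\mathbf V$ denote the values of these classes at $(\lambda,\delta)=(1,6+\varepsilon)$. All five are positive. We shall prove that $\xi^{\vir}_{g,k}$ takes a negative value there.

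For $i=0,1,2$, let $F_{i,j}(t):=\partial_\eta^j\bigl((t+\eta)^{r-i}f\bigr)|_{\eta=0}$, and put
\[
\langle w\rangle:=\int_0^\infty\frac{2w(t)\,dt}{e^{2\pi t}-1} .
\]
For even $q\geq2$ one has $\langle t^{q-1}\rangle=|B_q|/q$. Substitute $s=\ii\,t$ and $\zeta=\ii\,\eta$ in \eqref{eq:functional}, and divide by $(-1)^g2^T$. The Bernoulli sums in $X,Z_1,Z_2,-U,-V,-W$ then become the positive numbers
\begin{gather*}
X^+=\langle F_{0,g+1}\rangle,\qquad Z_1^+=\langle F_{1,g}\rangle,\qquad Z_2^+=\langle F_{2,g-1}\rangle,\\
U^+=\langle F_{0,g-1}\rangle,\qquad V^+=\langle tF_{0,g}\rangle,\qquad W^+=\langle t^2F_{0,g+1}\rangle .
\end{gather*}
We call these the \emph{main terms}. The contributions of the integral in \eqref{eq:functional}, normalized in the same way, are the \emph{error terms}.

\subsection{The main terms}
Call a polynomial \emph{admissible} if it is a positive combination of polynomials $t^ac_I$ with $a+|I|=n$. The polynomials $F_{0,g+1}$, $F_{1,g}$, $F_{2,g-1}$ and $f_{g+1-r}$ are admissible. Define the convex decreasing function
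\[
\phi(t):=\frac n\iota\arctan\frac\iota t\ \geq\ \frac n{0.825k}\arctan\frac{0.825k}t .
\]

\begin{lemma}\label{lem:growth}
Let $w$ be admissible. Then $w'/w$ is at least $0.88\,\phi$ for $t\geq1$, at least $0.97\,\phi$ for $t\geq\frac{14}9$, and at least $0.99\,\phi$ for $t\geq2$.
\end{lemma}

\begin{proof}
We may assume $w=t^ac_I$. The expression of $c_i$ through the Gamma function gives
\[
\frac{c_i'}{c_i}\geq\frac\pi2-\frac\pi{e^{\pi t}+1}-\operatorname{Im}\frac{\Gamma'}\Gamma\Bigl(\frac{i+1+\ii t}2\Bigr),
\]
and the second term can be omitted for odd $i$. The classical formula
\[
\frac{\Gamma'}\Gamma\bigl(z+\tfrac12\bigr)=\log z+\int_0^\infty\frac{2x\,dx}{(x^2+z^2)(e^{2\pi x}+1)}
\]
shows that the imaginary part is at most $\arctan(t/i)$. In the three ranges of $t$, the ratio of $\pi/(e^{\pi t}+1)$ to $\arctan(2/t)$ is below $0.12$, $0.03$ and $0.01$ respectively. It remains to prove
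\[
\frac at+\sum_{i\in I}\arctan\frac it\geq\phi(t).
\]

The function $x\mapsto\arctan(\sqrt x/t)/\sqrt x=\int_0^1t\,dy/(t^2+xy^2)$ is convex and decreasing. Distinct positive integers satisfy $\sum_{j\in J}j^3\geq|J|^2$. Applying this to the complement of $I$ gives
\[
\sum_{i\in I}i^3\leq T^2-(T-n)^2=n\iota^2 .
\]
Now apply Jensen's inequality, with weight $i$ at $x=i^2$ and weight $a$ at $x=0$.
\end{proof}

\begin{lemma}\label{lem:moment}
If $t_0\geq8$ and $\phi(t_0)\geq6.35$, then $\langle t^2w\rangle\geq t_0^2\langle w\rangle$ for every admissible $w$.
\end{lemma}

\begin{proof}
Let $\nu:=w/(e^{2\pi t}-1)$. For $t\geq2$ we have $\nu'/\nu\geq0.99\phi-6.284$, while $\int_2^\infty\nu'\leq0$. By Jensen's inequality, the mean of $t$ with respect to $\nu$ on $[2,\infty)$ is at least $t_0$. Consequently
\[
\int_2^\infty(t^2-t_0^2)\nu\geq\int_2^\infty(t-t_0)^2\nu .
\]
Since $\phi(t)\geq6.66\arctan(11.55/t)$, Lemma \ref{lem:growth} gives $\nu'/\nu\geq1.8$ on $[1,4]$. The interval $[3,4]$ alone thus contributes at least $\frac14e^{1.8}t_0^2\nu(2)>t_0^2\nu(2)$ to the right hand side.

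It remains to check that $\int_0^2\nu\leq\nu(2)$. The polynomial $w$ is odd. It is divisible by $t^3$, because $n$ exceeds the sum of $k$ and of all even numbers up to $k$. Hence $\int_0^1\nu\leq w(1)/240\leq2.3\,\nu(1)$, and
\[
\int_0^2\nu\leq\Bigl(2.3e^{-1.8}+\frac1{1.8}\Bigr)\nu(2)<\nu(2).\qedhere
\]
\end{proof}

The upper bound in Lemma \ref{lem:ratio} says that $(t+\eta)\partial_\eta f\leq Tf$ coefficientwise in $\eta$. Multiplying $f$ by $t+\eta$ raises the constant by one, so $tF_{i,j+1}\leq(N-i-j)F_{i,j}$. By the Leibniz rule it follows that
\begin{align*}
F_{0,g}&=tF_{1,g}+gF_{1,g-1}\geq\tfrac32\,tF_{1,g},\\
F_{0,g}&\geq2g\,tF_{2,g-1}+g(g-1)F_{2,g-2}\geq\tfrac{5g}2\,tF_{2,g-1}.
\end{align*}
For $t_0$ as in Lemma \ref{lem:moment}, we conclude that
\begin{equation}\label{eq:mainterms}
\begin{gathered}
U^+\geq\frac{V^+}{2g-1},\qquad W^+\leq(2g-2)V^+,\\
X^+\leq\frac{(2g-2)V^+}{t_0^2},\qquad Z_1^+\leq\frac{2V^+}{3t_0^2},\qquad Z_2^+\leq\frac{2V^+}{5gt_0^2}.
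\end{gathered}
\end{equation}

\subsection{The error terms}

\begin{lemma}\label{lem:error}
At $(\lambda,\delta)=(1,6+\varepsilon)$, the error terms contribute at most $X^+$ in absolute value to the normalized bracket in Theorem \ref{thm:class}. The error term of $Z_1$ has absolute value less than $Z_1^+$.
\end{lemma}

\begin{proof}
Put $M:=g+1-r=T-n$, $\tau:=k/9$ and $A:=f_M(\tau)$. We have $\rho(\tau)\leq9.2\tau$ and $M\leq0.36(n+1)$. By Lemma \ref{lem:ratio},
\[
f_{M-1}(\tau)\leq0.37kA,\qquad f_{M-3}(\tau)\leq(0.37k)^3A .
\]
Set
\[
S(m,b):=\sum_q\bigl([t^q]f_{m-q}\bigr)\int_0^1x^q(1-x)^b\,dx .
\]
Substitute $t=-x\eta$ in the integral in \eqref{eq:functional}. The error terms of $X,Z_1,Z_2$ are then bounded by $(g+1-i)!\,S(M-1,r-i)$, for $i=0,1,2$ respectively. Those of $W,V,U$ are bounded by $(g+1-i)!\,S(M-3,r)$, for $i=0,1,2$ respectively.

Only terms with $q\geq2$ occur in these sums, again because $n>k+k(k+2)/4$. Using $[t^q]f_j\leq f_j(\tau)\tau^{-q}$ and Lemma \ref{lem:ratio}, we get in all six cases
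\[
S(m,b)\leq\frac{f_m(\tau)}{b+1}\sum_{q=2}^m\ \prod_{l=1}^qx_l,\qquad x_l:=\frac{9.2\,l(M-l)}{(n+1+l)(r-1+l)} .
\]
We claim that $x_l\leq0.92$. Since $M\leq\frac{2g+4}3$ and $r-1\geq\frac{g-4}3$, this is a quadratic inequality in $l$, which follows from $(13g+50)^2\leq264(g-1)(g-4)$. Also $x_l\leq3.32\,l/(12+l)$, so $x_1x_2\leq0.13$ and $x_1x_2x_3\leq0.081$. Therefore
\[
S(m,b)\leq\frac{1.2\,f_m(\tau)}{b+1}.
\]
The total contribution of the error terms is thus at most $1.2\,(g+1)!\,A$ times
\[
0.37k\Bigl(\frac{g\mathbf B}{2(r+1)}+\frac{\mathbf L}{g+1}+\frac{r\mathbf P}{g(g+1)}\Bigr)+\frac{(0.37k)^3}{r+1}\Bigl(\frac{\mathbf U+\mathbf V}{g(g+1)}+\frac{\mathbf B}{2g}\Bigr).
\]
We have $\mathbf B\leq2.3$, $\mathbf P\leq g+1$ and $\mathbf L\leq g^2/(k-7)$. By \eqref{eq:num}, the first bracket is at most $k/2+4.45$, the second is at most $1.1$, and $r+1\geq k^2/16$. So the total is at most $\frac12k^2(g+1)!\,A$.

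We now bound $X^+$ from below. Let $\frac k2\leq t\leq\frac k2+1$, so that $x:=t/k$ lies in $[\frac12,\frac47]$. By Lemma \ref{lem:growth} and the convexity of $\phi$,
\[
\log\frac{f_M(t)}A\geq\frac{0.97\,n}{0.825}\Bigl(x-\frac19\Bigr)\arctan\frac{1.65}{x+1/9}\geq1.11\,nx .
\]
By \eqref{eq:num} this is at least $2\pi t-\log5$. Thus $f_M(t)e^{-2\pi t}\geq A/5$.

By Lemma \ref{lem:ratio} and \eqref{eq:num}, we have $f_{j+1}\geq f_j/(0.8\rho(t))$ for $j\leq g$. Therefore
\[
\frac{F_{0,g+1}(t)}{(g+1)!}=\sum_a\binom rat^af_{M+a}(t)\geq\Bigl(1+\frac t{0.8\rho(t)}\Bigr)^rf_M(t)\geq1.55^rf_M(t).
\]
Integrating over our interval gives $X^+\geq\frac25\,1.55^r(g+1)!\,A$. Since $1.55^r\geq1.55^{(T-1)/8}\geq\frac54k^2$, the first claim follows.

In the same way $Z_1^+\geq\frac25\,1.55^{r-1}g!\,A$, whereas the error term of $Z_1$ is at most $0.45k\,g!\,A/r$.
\end{proof}

\subsection{The slope estimate}

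\begin{proposition}\label{prop:slope}
Writing $\xi^{\vir}_{g,k}=a\lambda-b\delta$, one has $a<(6+\varepsilon)b$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:error}, $Z_1$ has sign $(-1)^g$. Hence so does the constant $c$ of Theorem \ref{thm:class}. Thus $a-(6+\varepsilon)b$ is bounded above by a positive multiple of
\[
\frac12\Bigl(gX^++\frac{W^+}g\Bigr)\mathbf B+rZ_1^+\mathbf L+r(r-1)Z_2^+\mathbf P-U^+\mathbf U-\frac{V^+}g\mathbf V+X^+ .
\]
By \eqref{eq:mainterms}, this is negative provided there is some $t_0\geq8$ with $\phi(t_0)\geq6.35$ and
\[
t_0^2>Y:=\frac{g(g-1)\mathbf B+2g+\frac23r\mathbf L+\frac{2r(r-1)}{5g}\mathbf P}{\frac1{2g-1}\mathbf U+\frac1g\mathbf V-\frac{g-1}g\mathbf B}.
\]
For $g<80$ the denominator of $Y$ is at least $0.75g-0.8$. For $g\geq80$ it is at least $0.75g-2.2$, and
\begin{equation}\label{eq:Y}
Y\leq\frac{2.27g^2+\frac23r\bigl(\frac{g^2}{k-7}-2g\bigr)+0.4r^2}{0.75g-2.2}.
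\end{equation}

For $g\leq95$ the following table gives a suitable $t_0$. In each row $\phi(t_0)$ is smallest at the first genus and $Y$ is largest at the last.
\[
\begin{array}{c|c|c|c|c}
g&k&t_0&\phi(t_0)\geq&Y\leq\\ \hline
40\mbox{--}41&14&8&6.43&61\\
42\mbox{--}43&14&9.15&6.36&83\\
44&14&10&6.39&95\\
45&14&10.5&6.37&108\\
46\mbox{--}49&15&10&6.42&98\\
50\mbox{--}51&15&11.5&6.52&124\\
52\mbox{--}57&16&12&6.39&136\\
58\mbox{--}64&17&13.5&6.50&158\\
65\mbox{--}71&18&15&6.70&177\\
72\mbox{--}79&19&15&7.29&207\\ \hline
80\mbox{--}84&20&21&6.36&439\\
85\mbox{--}87&20&22.5&6.45&500\\
88\mbox{--}95&21&23.5&6.37&541
\end{array}
\]

For $g\geq96$ take $t_0=g/4$. Since $\iota^2<10g/3$ and $\arctan x\geq3x/(3+x^2)$, we have
\[
\phi(t_0)\geq\frac{2g-3}{g/4+4.45}\geq6.35 .
\]
The definition of $k$ gives $k-7\geq1.43\sqrt g$ and $r\leq0.58g$. By \eqref{eq:Y},
\[
Y\leq g\bigl(2.25+0.375\sqrt g\bigr)<g^2/16=t_0^2.\qedhere
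\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:psef} and Proposition \ref{prop:slope}, there is an effective $\mathbb Q$-divisor on $\cM^\circ$ of class $a\lambda-b\delta$ with $0\leq a<(6+\varepsilon)b$. Removing $\Delta_0$ from it only increases $b$. Taking the closure and rescaling, we obtain an effective $\mathbb Q$-divisor $D_1$ on $\mm_g$, without boundary components, of class
\[
a_1\lambda-\delta_0-\sum_{i\geq1}b_i\delta_i,\qquad a_1<6+\varepsilon .
\]
Moving the point of attachment in $\Delta_i$ shows that $b_i\geq0$. A pencil of elliptic tails gives $b_1\geq12-a_1>1$.

To control the remaining boundary coefficients, let $D_2$ be a Brill-Noether divisor if $g$ is odd, and the Petri divisor if $g=2d-2$ is even. By \cite[Theorems 1 and 2]{EH1}, their classes are positive multiples of
\[
(g+3)\lambda-\tfrac{g+1}6\delta_0-\sum_{i\geq1}i(g-i)\delta_i
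\]
and of
\[
(6d^2+d-6)\lambda-d(d-1)\delta_0-(2d-3)(3d-2)\delta_1-3(d-2)(4d-3)\delta_2-\cdots,
\]
where in the second class the coefficient of $-\delta_i$ increases with $i$. Scale $D_2$ so that the coefficient of $-\delta_0$ is $1$. Its $\lambda$-coefficient is then less than $6+\frac{14}g$. The coefficient of $-\delta_1$ is at least $1$, and that of $-\delta_i$ is at least $10$ for $i\geq2$.

In $D:=\frac9{10}D_1+\frac1{10}D_2$ every $-\delta_i$ therefore has coefficient at least $1$, and
\[
s(D)<6+\frac{9\varepsilon}{10}+\frac{1.4}g .
\]
The right hand side equals $6+\frac{9.95}g$ for $40\leq g<80$, and $6-\frac{0.04}g$ for $g\geq80$. An integral multiple of $D$ is the required divisor.
\end{proof}

\begin{thebibliography}{NOOU}

\bibitem[AIK]{AIK} A. Altman, A. Iarrobino and S. Kleiman, \emph{Irreducibility of the compactified Jacobian}, in: Real and complex singularities (Oslo 1976), 1--12.

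\bibitem[BG]{BG} B. Bakker and S. Grushevsky, \emph{The asymptotic slopes of $\mm_g$ and $\overline{\mathcal A}_g$}, arXiv:2612.02343.

\bibitem[BF]{BF} K. Behrend and B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).

\bibitem[CFM]{CFM} D. Chen, G. Farkas and I. Morrison, \emph{Effective divisors on moduli spaces of curves and abelian varieties}, Clay Math. Proc. 18 (2013).

\bibitem[EH1]{EH1} D. Eisenbud and J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq23$}, Invent. Math. 90 (1987).

\bibitem[EH2]{EH2} D. Eisenbud and J. Harris, \emph{Irreducibility of some families of linear series with Brill-Noether number $-1$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[Fal]{Fal} G. Faltings, \emph{Moduli-stacks for bundles on semistable curves}, Math. Ann. 304 (1996).

\bibitem[F]{F} G. Farkas, \emph{Non-abelian Brill-Noether divisors and the Kodaira dimension of $\mm_{19}$ and $\mm_{20}$}, arXiv:2612.45211.

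\bibitem[FJP]{FJP} G. Farkas, D. Jensen and S. Payne, \emph{The non-abelian Brill-Noether divisor on $\mm_{13}$ and the Kodaira dimension of $\overline{\mathcal R}_{13}$}, arXiv:2110.09553.

\bibitem[FP]{FP} G. Farkas and M. Popa, \emph{Effective divisors on $\mm_g$, curves on $K3$ surfaces and the Slope Conjecture}, J. Algebraic Geom. 14 (2005).

\bibitem[FV]{FV} G. Farkas and A. Verra, \emph{The moduli space of curves of genus $16$ is uniruled}, arXiv:2610.12364.

\bibitem[FL]{FL} W. Fulton and R. Lazarsfeld, \emph{Positive polynomials for ample vector bundles}, Ann. of Math. 118 (1983).

\bibitem[JK]{JK} L. Jeffrey and F. Kirwan, \emph{Intersection theory on moduli spaces of holomorphic bundles of arbitrary rank on a Riemann surface}, Ann. of Math. 148 (1998).

\bibitem[KT]{KT} A. N. Kirillov and M. Taneda, \emph{Generalized Umemura polynomials}, Rocky Mountain J. Math. 32 (2002).

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford, 1995.

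\bibitem[MY]{MY} M. Maruyama and K. Yokogawa, \emph{Moduli of parabolic stable sheaves}, Math. Ann. 293 (1992).

\bibitem[Mu]{Mu} S. Mukai, \emph{Non-abelian Brill-Noether theory and Fano $3$-folds}, Sugaku Expositions 14 (2001).

\bibitem[NR]{NR} M. S. Narasimhan and T. R. Ramadas, \emph{Factorisation of generalised theta functions I}, Invent. Math. 114 (1993).

\bibitem[NOOU]{NOOU} M. Noumi, S. Okada, K. Okamoto and H. Umemura, \emph{Special polynomials associated with the Painlev\'e equations II}, in: Integrable systems and algebraic geometry, World Scientific, 1998.

\bibitem[Ok]{Ok} S. Okada, \emph{Pfaffian formulas and Schur $Q$-function identities}, Adv. Math. 353 (2019).

\bibitem[Pr]{Pr} P. Pragacz, \emph{Algebro-geometric applications of Schur $S$- and $Q$-polynomials}, Lecture Notes in Math. 1478 (1991).

\bibitem[Ra]{Ra} H. Rademacher, \emph{On the Phragm\'en-Lindel\"of theorem and some applications}, Math. Z. 72 (1959).

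\bibitem[ST]{ST} A. Szenes and O. Trapeznikova, \emph{The parabolic Verlinde formula: iterated residues and wall-crossings}, Geom. Topol. 28 (2024).

\bibitem[T1]{T1} M. Teixidor i Bigas, \emph{Injectivity of the symmetric map for line bundles}, Manuscripta Math. 112 (2003).

\bibitem[T2]{T2} M. Teixidor i Bigas, \emph{Petri map for rank two bundles with canonical determinant}, Compos. Math. 144 (2008).

\bibitem[Th]{Th} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).

\bibitem[Vi]{Vi} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983).

\end{thebibliography}

\end{document}
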